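\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Uniformization of varieties by Drinfeld half-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-Archimedean analogue of Yau's characterization of ball quotients. A surface is a quotient of a Drinfeld half-space by a torsion-free cocompact lattice if and only if $c_1^2=3c_2\neq0$ and it has a semistable model whose strata are complements of essential hyperplane arrangements. We obtain a similar criterion in every dimension, with an additional condition on the arrangements. It follows that a compact quotient of the complex $2$-ball with such a reduction at one prime is arithmetic.
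\end{abstract}

\maketitle

\section*{Introduction}

This paper gives an intrinsic characterization of the varieties uniformized by Drinfeld's half-spaces. For a non-Archimedean local field $K$, the half-space $\Omega^n_K$ is what remains of the analytic projective space once the $K$-rational hyperplanes are removed. Its quotient by a torsion-free cocompact lattice of $\PGL_{n+1}(K)$ is a smooth projective variety. Say that a variety over a discretely valued field has \emph{linear reduction} if it has a semistable model all of whose strata are complements of essential hyperplane arrangements. We show that a surface with linear reduction satisfies $c_1^2\leqslant 3c_2$ in every characteristic, and that
\[
\text{linear reduction and } c_1^2=3c_2\neq 0
\quad\Longleftrightarrow\quad
\text{uniformization by some }\Omega^2_K .
\]
The left-hand side mentions no group, building or local field. All three are produced by the proof.

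In dimension $n\geqslant3$ we prove the same equivalence with the relation $2c_1c_{n-1}=n(n+1)c_n\neq0$. There we must add to the left-hand side a condition of Sylvester--Gallai type on the arrangements, which we call thickness. We do not know whether it can be dropped.

For curves, Mumford proved both that Schottky quotients have totally degenerate reduction and that every curve with such a reduction is a Schottky quotient \cite{Mu1}. Mustafin \cite{Mus} and Kurihara \cite{Ku} constructed the quotients of $\Omega^n_K$ and showed that their Chern numbers are proportional to those of $\PP^n$. By Yau's theorem \cite{Yau}, in characteristic zero they are therefore complex ball quotients; Mumford's fake projective plane \cite{Mu2} is the best known example. The quotient determines the lattice \cite{Be1,IK}, and certain Shimura varieties are known to be of this form \cite{RZ,Va}. To our knowledge, no criterion was available for recognizing these quotients among all varieties when $n\geqslant2$.

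Our starting point is the work of R\'emy, Thuillier and Werner \cite{RTW}. They observed that the invertible functions on a Drinfeld half-space over a finite field recover the fan of its wonderful compactification, which is a vectorial building, and deduced that automorphisms are linear. We apply the same principle to a whole degeneration. Linear reduction is the local condition behind tropically smooth degenerations \cite{IKMZ}, and in dimension one it singles out Mumford curves (compare \cite{Je}). For a single line arrangement, the logarithmic inequality $\bar c_1^2\leqslant3\bar c_2$ and its equality case are due to Eterovi\'c, Figueroa and Urz\'ua \cite{EFU}, who derive them from the de Bruijn--Erd\H{o}s theorem; see also \cite{Man}. We also use the weights that define Chern classes of matroids and tropical manifolds \cite{LRS1,LRS2}.

The argument runs as follows. Invertible functions on the strata give the dual complex an integral affine structure and a canonical decomposition into cells. In Proposition \ref{prop-building} we write a Chern number as a sum over the two-dimensional cells. Its vanishing forces all cells to be simplices and the universal cover to be a Euclidean building. For surfaces this building could a priori be exotic. We then lift its Busemann functions to invertible analytic functions, and prove by a maximum principle that these span a space of dimension $n+1$ (Proposition \ref{prop-span}). This embeds the building at infinity in a projective space over the ground field, which yields both the local field and the uniformizing map.

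\section{Linear reduction and uniformization}

Let $k$ be a complete discretely valued field with valuation ring $R$, uniformizer $\varpi$ and algebraically closed residue field $\kappa$. We normalize $\val\varpi=1$. The characteristics of $k$ and $\kappa$ are arbitrary. Throughout, $X$ is a smooth, proper, geometrically connected $k$-variety of dimension $n\geqslant2$, and $r=n+1$.

A $\kappa$-variety is \emph{linear} if it is a point or is isomorphic to the complement in a projective space of finitely many hyperplanes with empty intersection. Such an arrangement is \emph{thick} if the intersection of any two of its hyperplanes lies on a third one. Products of linear varieties are linear.

\begin{defn}
A \emph{linear model} of $X$ is a regular, proper, flat $R$-model $\XX$ whose special fiber $\bigcup_v Y_v$ is a reduced simple normal crossing divisor, such that every non-empty stratum
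\[
Y_\sigma^\circ=\bigcap_{v\in\sigma}Y_v-\bigcup_{v\notin\sigma}Y_v\qquad(\sigma\neq\varnothing)
\]
is linear. It is \emph{thick} if every $n$-dimensional stratum with non-zero Euler characteristic is the complement of a thick arrangement. We say that $X$ has \emph{(thick) linear reduction} if it acquires such a model over a finite extension of $k$.
\end{defn}

Write $X_\Gamma$ for the projective variety $\Gamma\backslash\Omega^n_K$. We call $X$ a \emph{Drinfeld quotient} if there are a finite extension $k'/k$, a closed local subfield $K\subset k'$ and a torsion-free cocompact lattice $\Gamma\subset\PGL_r(K)$ such that $X\otimes_kk'\simeq X_\Gamma\otimes_Kk'$.

\begin{thm}\label{main}\leavevmode
\begin{itemize}
\item[(i)] A surface with linear reduction satisfies $c_1^2\leqslant3c_2$. A surface is a Drinfeld quotient if and only if it has linear reduction and $c_1^2=3c_2\neq0$.
\item[(ii)] In any dimension $n\geqslant2$, the variety $X$ is a Drinfeld quotient if and only if it has thick linear reduction and
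\[
2c_1c_{n-1}=n(n+1)c_n\neq0 .
\]
\end{itemize}
\end{thm}

The proof has a combinatorial step and an analytic step. The rest of this section describes the structure on the dual complex that is used in both.

\smallskip
Let $U\subset\PP(V)=\mathrm{Proj}(\mathrm{Sym}\,V)$ be linear. A \emph{flat} is a subspace $A\subset V$ spanned by equations of hyperplanes of the arrangement, and $\rk A=\dim A$. For flats $A\subsetneq B$ there is an induced arrangement in $\PP(B/A)$. Let $M=\OO(U)^\times/\kappa^\times$ and let $N$ be the dual lattice. Blowing up the subspaces $\PP(V/A)$ by increasing dimension gives the wonderful compactification $W$. It has one boundary divisor $E_A$ for each flat $A\neq0,V$. Put $\eps_A=\ord_{E_A}\in N$ and $\eps_0=\eps_V=0$. Thus $\eps_A$ is the indicator vector of the equations lying in $A$, modulo constant vectors. We use the following standard facts \cite{DP,AK,FR,MS,Cr}.

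\begin{itemize}
\item[(a)] The flags of flats span a unimodular fan in $N_\RR$. Its support $\Trop(U)$ contains the restriction to $M$ of every real valuation of $\kappa(U)/\kappa$. The variety $W$ is the closure of $U$ in the associated toric variety, and $\Omega^1_W(\log)$ is generated by $d\log M$. The stratum of a flag $A_1\subset\dots\subset A_j$ is the product of the complements for $A_1,A_2/A_1,\dots,V/A_j$. Its units modulo constants are the elements of $M$ that vanish on the corresponding cone.
\item[(b)] For $z\in\Trop(U)$, let $d(z)$ be the dimension of the space of translations preserving the star of $\Trop(U)$ at $z$ (its lineality space). The connected components of $\{d=j\}$ are the relative interiors of the $j$-dimensional cones of a fan, the \emph{coarse fan}. We have $U\simeq U'\times T$, where $U'$ is linear and $T$ is the torus corresponding to the lineality space of $\Trop(U)$.
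\item[(c)] The integer $\beta(U)=(-1)^{\dim U}\chi(U)$ is non-negative. It is positive if and only if $d(0)=0$, which means that the arrangement is irreducible.
\end{itemize}

If the arrangement is thick, then all the arrangements $B/A$ are thick, hence irreducible. In that case the coarse fan is the fan of flags.

\begin{lemma}\label{lem-toroidal}
Let $Y$ be a smooth proper $\kappa$-variety with a simple normal crossing divisor $D$ all of whose strata, including $U=Y-D$, are linear. Then $Y$ and $W$ have a common toroidal modification.
\end{lemma}

In particular, the cone complex of $(Y,D)$ is a unimodular fan with support $\Trop(U)$, the units on its strata are as in (a), and $\Omega^1_Y(\log D)$ is globally generated. Indeed, toroidal modifications affect none of the last two properties, nor the support and its integral structure.

\begin{proof}
We argue by induction on $\dim Y$, so that $K_Y+D$ is nef on $D$ by adjunction. By (a), the cone complex of $Y$ maps to $\Trop(U)$. Choose a smooth toroidal modification $(Y',D')$ of $Y$ such that each cone maps into the cone of a flag. The identity of $U$ then extends to $f:Y'\to W$. The determinant of
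\[
f^*\Omega^1_W(\log)\longrightarrow\Omega^1_{Y'}(\log D')
\]
vanishes on an effective $f$-exceptional divisor $E$. Every contracted curve lies in $D'$, where $K_{Y'}+D'$ is nef. Hence $E$ is $f$-nef, and $E=0$ by the negativity lemma \cite[Lemma 3.39]{KM}, which holds in every characteristic. So the displayed map is an isomorphism.

Taking residues, we see that each cone of $Y'$ maps injectively to $N_\RR$. Choose a unimodular refinement of the fan of $W$ in which these images are unions of cones, and pull it back to $Y'$. We obtain a proper birational morphism $Y''\to W'$ which maps each cone bijectively onto a cone and is an isomorphism on logarithmic differentials. It is therefore \'etale on each stratum, hence quasi-finite. By Zariski's main theorem it is an isomorphism.
\end{proof}

Now let $\XX$ be a linear model and $\Sigma$ its dual complex. Write $U_v=Y_v^\circ$, and let $Y_\sigma$ be the closure of $Y_\sigma^\circ$. By the lemma, sending each neighbor $v'$ of $v$ to $\ord_{Y_v\cap Y_{v'}}$ identifies the star of $v$ with a neighborhood of $0$ in $\Trop(U_v)$.

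These charts are compatible. Let $a$ be a function that is affine on simplices and integral at vertices, and let $v\in\sigma$. We claim that $a-a(v)$ agrees with an element of $M_v$ near the interior of $\sigma$ if and only if
\begin{equation}\label{eq-aff}
\OO\Bigl(\sum_w a(w)Y_w\Bigr)\ \text{ is trivial on }Y_\sigma .
\end{equation}
By unimodularity we may subtract a constant and an element of $M_v$ so that $a$ vanishes on $\sigma$; this changes neither condition. The claim is then the description of the units on $Y^\circ_\sigma$. Since \eqref{eq-aff} does not involve $v$, we obtain a sheaf of \emph{integral affine functions} on $\Sigma$. In particular $d$ is well defined on $\Sigma$, and it is constant on open simplices.

A \emph{node} is a point where $d=0$, that is, a vertex $v$ with $\beta(U_v)>0$. To define the \emph{$j$-cells}, take the $j$-simplices on whose interior $d=j$, glue them along the $(j-1)$-faces on whose interior $d=j$, and take connected components. A $j$-cell is a compact space mapping to $\Sigma$, locally isomorphic to a $j$-dimensional cone of a coarse fan. It thus has an integral affine structure with locally convex boundary. Along the interior of a cell, $\Sigma$ is locally the product of the cell with a fan. Stars and affine functions can therefore be transported along it.

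The next lemma is a variant of the Tietze--Nakajima convexity theorem, with integrality in place of completeness.

\begin{lemma}\label{lem-convex}
If a $j$-cell $C$ contains a node, then the developing map identifies its universal cover $\widetilde C$ with a closed convex subset of $\RR^j$ containing no line.
\end{lemma}

\begin{proof}
Place a lift $x$ of the node at the origin. Choose an integral linear form $\lambda$ which is positive on the non-zero vectors of the cone of $\widetilde C$ at $x$. Let $P_t$ be the component of $\{\lambda\leqslant t\}\subset\widetilde C$ containing $x$. We show by induction that $P_t$ is compact for integers $t\geqslant0$, starting from $P_0=\{x\}$.

Since $\lambda$ is integral at vertices, $\{\lambda<t+1\}$ retracts by deformation onto the subcomplex spanned by the vertices with $\lambda\leqslant t$. So every simplex meeting the component $O$ of $x$ in $\{\lambda<t+1\}$ has a vertex in $P_t$, and $\overline O$ is compact. By local convexity $\overline O$ is open in $\{\lambda\leqslant t+1\}$. Hence $P_{t+1}=\overline O$.

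Any two points of $P_t$ are joined in $P_t$ by a shortest path for the pulled-back Euclidean metric. By local convexity this path develops onto a segment. So the developing map is injective on $P_t$, with convex image. The $P_t$ exhaust $\widetilde C$, so the same holds on $\widetilde C$. It follows that $P_t=\{\lambda\leqslant t\}$. These sets being compact, the image is closed and contains no line.
\end{proof}

Finally, we recall two results of incidence geometry.
\begin{itemize}
\item[(d)] An arrangement of non-concurrent lines has at least as many intersection points as lines. Equality holds only for a near-pencil, which is reducible, and for a finite projective plane, which is thick \cite{dBE}.
\item[(e)] Let $L$ be a field. If an abstract projective space of dimension $n\geqslant2$ is embedded as a spanning subset of $\PP^n(L)$, preserving collinearity and non-collinearity, then in suitable coordinates it is $\PP^n(L_0)$ for a subfield $L_0\subset L$. This is the classical coordinatization of von Staudt.
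\end{itemize}

\section{Step 1 -- Chern numbers and the dual complex}

Write $\bar c_i$ for the Chern classes of the cotangent bundle, and set
\[
\Phi=\binom{n+1}{2}\bar c_n-\bar c_1\bar c_{n-1}.
\]
The numerical condition of Theorem \ref{main} reads $\Phi(X)=0$ and $\bar c_n(X)\neq0$. The goal of this section is the following statement.

\begin{prop}\label{prop-building}
Suppose that $X$ has a thick linear model, that $\Phi(X)=0$ and that $\bar c_n(X)\neq0$. Then there are a finite field $\mathbf F_q\subset\kappa$ and an integer $\ell\geqslant1$ with the following properties.
\begin{itemize}
\item[(i)] The arrangement at each node consists of all $\mathbf F_q$-rational hyperplanes.
\item[(ii)] Each cell is a standard simplex dilated by $\ell$, whose vertices are nodes.
\item[(iii)] These cells make the universal cover $\BB$ of $\Sigma$ a building of type $\widetilde A_n$. The edge leaving a node in the direction $\eps_A$ increases the type by $\rk A\in\ZZ/r$.
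\end{itemize}
\end{prop}

For a linear variety $U$ we use the same notation $\bar c_i$ and $\Phi$ for the bundle $\Omega^1_W(\log)$. The relative logarithmic cotangent bundle of a linear model restricts on $Y_v$ to $\Omega^1_{Y_v}(\log)$. So Lemma \ref{lem-toroidal} gives
\begin{equation}\label{eq-sum}
\bar c_n(X)=\sum_{x\text{ node}}\beta(U_x),\qquad \Phi(X)=\sum_{x\text{ node}}\Phi(U_x).
\end{equation}
The other vertices do not contribute: there $U_v\simeq U'\times\mathbf G_m$, and the Chern classes are pulled back from dimension $n-1$.

The classes $\bar c_i$ restrict on each closed stratum of $W$ to the analogous classes of that stratum. In particular
\[
w_A:=E_A\cdot\bar c_{n-1}=\beta(A)\beta(V/A).
\]

\begin{lemma}\label{lem-chern}
For every linear variety $U$ of dimension $n$,
\[
\Phi(U)=\sum_A\Bigl(\frac r2-\rk A\Bigr)w_A=-\Bigl(\sum_AE_A^2+\sum_{A\subsetneq B}E_AE_B\Bigr)\cdot\bar c_{n-2},
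\]
where the sums run over flats other than $0$ and $V$.
\end{lemma}

\begin{proof}
Let $D=\sum E_A$ and let $h$ be the hyperplane class. For any equation $e$ of the arrangement, $h=\sum_{A\ni e}E_A$. We first show that, in every dimension $n$,
\begin{equation}\label{eq-D}
(D-2h)\cdot\bar c_{n-1}=n\,\bar c_n .
\end{equation}
Let $\mu$ be the M\"obius function of the lattice of flats. Put $p_A(s)=\sum_{B\supset A}\mu(A,B)s^{r-\rk B}$ and $p_0=(s-1)\bar p$. The usual formulas for characteristic polynomials are $s\bar p=\sum_{B\not\ni e}\mu(0,B)s^{r-\rk B}$ and $\chi(V/A)=p_A'(1)$, together with
\[
\chi(A)=-\sum_{B\subset A}\mu(0,B)\rk B,\qquad \chi(A)=-\sum_{e\in B\subset A}\mu(0,B)\quad\text{if }e\in A.
\]
Since $\sum_{A\supset B}p_A=s^{r-\rk B}$, they give
\[
\sum_{A\neq0}\chi(A)p_A=sp_0'-rp_0,\qquad\sum_{A\ni e}\chi(A)p_A=\bar p .
\]
Subtract twice the second identity from the first and differentiate at $s=1$. The left side becomes $(-1)^{n-1}(D-2h)\bar c_{n-1}$, and the right side becomes $-n\bar p(1)=-n\chi(U)$. This proves \eqref{eq-D}. As $\bar c_1=-rh+\sum(\rk A)E_A$, the first equality of the lemma follows.

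The divisor $E_A$ is the product of the wonderful compactifications for $A$ and $V/A$, of dimensions $n_1=\rk A-1$ and $n_2=r-\rk A-1$. Let $h_i$ and $D_i$ be their hyperplane and boundary classes. Restricting $h=\sum_{B\ni e}E_B$ with $e\in A$ gives $-E_A|_{E_A}=h_1+D_2-h_2$. Hence
\[
-\Bigl(E_A+\frac12\sum_{B\neq A}E_B\Bigr)\Big|_{E_A}=\frac12(D_2-2h_2)-\frac12(D_1-2h_1).
\]
By \eqref{eq-D} on each factor, the product of this class with $\bar c_{n-2}$ is $\frac12(n_2-n_1)w_A=(\frac r2-\rk A)w_A$. Summing over $A$ gives the second equality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-building}]
By \eqref{eq-sum} there is at least one node. For the moment we consider only cells containing a node. Such a $1$-cell is a segment with a node at each end; we call it an \emph{edge}. By thickness, the cone of a cell at a node is the unimodular cone of a flag.

\smallskip
\emph{The $2$-cells are triangles.} Let $C$ be a $2$-cell. By Lemma \ref{lem-convex}, its boundary is a single circle, made of $m$ sides and $m$ corners. Consider a side from a corner $x$ to a corner $x'$, with primitive vector $a$. Let $b$ and $b'$ be the primitive vectors of the other sides leaving $x$ and $x'$. Then $b'=b-\delta a$ for an integer $\delta$. We claim that
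\begin{equation}\label{eq-polygon}
\sum_{\text{sides of }C}(\delta-1)\leqslant0,
\end{equation}
with equality only if $C$ is a dilated standard triangle. If all $\delta\leqslant0$, the inequality is strict. If some $\delta\geqslant1$, the convex set $\widetilde C$ lies in the triangle bounded by that side and the lines extending its neighbors. Then $C=\widetilde C$ is a polygon with unimodular corners. The $\delta$ are the self-intersections of the boundary curves of the associated smooth toric surface, so their sum is $12-3m$ \cite[\S2.5]{Fu}. The left side of \eqref{eq-polygon} is thus $12-4m$, which proves the claim.

Put $\omega(C)=\beta(Y^\circ_\sigma)$, where $\sigma$ is a $2$-simplex of $C$. This is independent of $\sigma$. Indeed, if $\sigma$ and $\sigma'$ meet along an interior $1$-simplex $\rho$ of $C$, then $Y^\circ_\rho\simeq U'\times\mathbf G_m$ by (b), and both $Y_\sigma^\circ$ and $Y^\circ_{\sigma'}$ are isomorphic to $U'$ by Lemma \ref{lem-toroidal}. At a corner given by flats $A\subsetneq B$ we find
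\[
\omega(C)=E_AE_B\,\bar c_{n-2}=\beta(A)\beta(B/A)\beta(V/B)>0 .
\]

For a flat $A$ at a node $x$, put $s(x,A)=-E_A^2\,\bar c_{n-2}$. Divisors of units have degree zero on $E_A\,\bar c_{n-2}$, so
\[
\sum_{B\neq A}(E_AE_B\,\bar c_{n-2})\,\eps_B=s(x,A)\,\eps_A .
\]
Consider an edge with ends $(x,A)$ and $(x',A')$, and transport this relation along it from both ends. Summing over the sides of $2$-cells lying on this edge, we get $\sum\omega b=s(x,A)a$ and $\sum\omega b'=-s(x',A')a$. Therefore $\sum\omega\delta=s(x,A)+s(x',A')$. Now sum over all edges, and recall that each $2$-cell has as many sides as corners. By Lemma \ref{lem-chern} and \eqref{eq-sum},
\begin{equation}\label{eq-global}
\Phi(X)=\sum_C\omega(C)\sum_{\text{sides of }C}(\delta-1).
\end{equation}
Since $\Phi(X)=0$, equality holds in \eqref{eq-polygon} for every $C$.

\smallskip
\emph{All cells are simplices.} Let $C$ be an $n$-cell, $x$ a node of $\widetilde C$, and $a_1,\dots,a_n$ the primitive edge vectors at $x$. The $2$-faces through $x$ are dilated standard triangles. So these edges have a common length $\ell$, and the $n$ edges at $x+\ell a_1$ lead to $x$ and to the other points $x+\ell a_i$. By convexity, $\widetilde C$ is the simplex with these $n+1$ vertices, and so is $C$.

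The union of these simplices is closed in $\Sigma$. It is also open: the star is locally constant along each open face, so an $n$-cell meeting such a face contains it, and hence contains a node. As $\Sigma$ is connected, this proves (ii). We call the $n$-cells \emph{chambers} and the $(n-1)$-cells \emph{panels}.

\smallskip
\emph{The vertices of a chamber are cyclically ordered.} At a vertex $x$, a chamber is given by a complete flag $0=A_0\subset A_1\subset\dots\subset A_r=V$. This numbers the other vertices $x_1,\dots,x_n$; put $x_0=x_r=x$. For $1\leqslant i\leqslant n$, let $q+1\geqslant3$ be the number of flats $A$ strictly between $A_{i-1}$ and $A_{i+1}$. They correspond to the chambers along the panel opposite to $x_i$, and
\[
\sum\eps_A=\eps_{A_{i+1}}+q\,\eps_{A_{i-1}}.
\]
So, in the affine space obtained by transport along this panel, the $q+1$ vertices opposite to it add up to $x_{i+1}+qx_{i-1}$. Since $q\neq1$ and $x_{i+1}\neq x_{i-1}$, this characterizes $q$ and the successor $x_{i+1}$ of $x_i$ without reference to $x$.

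The cyclic permutations defined by two vertices $x$ and $x'$ therefore agree outside $\{x,x'\}$. They have the same sign, so they are equal. It follows that labelling the edge $\eps_A$ by $\rk A$ defines a cocycle with values in $\ZZ/r$, and hence a type function on the nodes of $\BB$.

\smallskip
\emph{The arrangements are projective spaces.} Let $f_i$ be the number of pairs formed by a node and a flag at it which omits exactly the rank $i$. Such a pair is a panel with a marked vertex. By the cyclic order, the $n$ vertices of a panel give each value of $i$ once. So $f_1=\dots=f_n$. On the other hand, $f_i-f_{i+1}$ is a sum over the flags omitting exactly the ranks $i$ and $i+1$. Each term is the number of points minus the number of lines of a line arrangement $A_{i+2}/A_{i-1}$. By (d) and thickness, every interval of rank $3$ in the lattice of flats at a node is a projective plane.

It follows by induction on the rank that a flat $A$ of rank $2$ and a flat $H$ of corank $1$ always contain a common flat of rank $1$. Indeed, take an equation $e\in H$, which we may assume is not in $A$. The induction hypothesis in $V/\langle e\rangle$ gives a flat of rank $2$ in $H\cap(A+\langle e\rangle)$, and this flat meets $A$ in the plane $A+\langle e\rangle$. This is the usual criterion for a geometric lattice to be modular. Being thick, the lattice is that of a projective space. Now (e) gives (i), the integer $q$ being the same at all vertices of a panel.

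\smallskip
The chambers of $\BB$ thus form a chamber system of type $\widetilde A_n$ whose proper residues are spherical buildings. It is simply $2$-connected, because $\BB$ and the links of its faces of codimension at least $3$ are simply connected. By Tits' local theorem, a simply $2$-connected chamber system of Coxeter type whose spherical residues of rank $3$ are buildings is a building \cite{Ti}, \cite[Theorem 4.9]{Ro}. This proves (iii).
\end{proof}

\section{Step 2 -- Construction of the local field}

We keep the hypotheses of Proposition \ref{prop-building}. Let $\Gamma=\pi_1(\Sigma)$. The covering $\BB\to\Sigma$ defines a formal scheme $\widetilde\XX$, Zariski locally isomorphic to the completion of $\XX$. Its components $Y_v$ are indexed by the vertices of the triangulation of $\BB$ lifted from $\Sigma$. In this section ``vertex'' refers to that triangulation, whereas nodes, edges, faces and chambers are those of the building. The generic fiber $\widetilde X$ satisfies $\Gamma\backslash\widetilde X=X^{\rm an}$, and it has a retraction $\tau:\widetilde X\to\BB$ \cite{Be2}.

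For Mumford curves, the following lemma is the familiar correspondence between harmonic cochains and invertible functions \cite{vdP}.

\begin{lemma}\label{lem-units}
For every integral affine function $a$ on $\BB$ there is $u\in\OO(\widetilde X)^\times$, unique up to $R^\times$, such that $\val u=a\circ\tau$.
\end{lemma}

\begin{proof}
Let $Y$ be the special fiber of $\widetilde\XX$. Resolve $\OO_Y$ by the sheaves $\OO_{Y_\sigma}$. The $Y_\sigma$ are connected, and $H^1(Y_v,\OO)=0$ by Lemma \ref{lem-toroidal}. Hence $H^0(Y,\OO)=\kappa$ and $H^1(Y,\OO)=H^1(\BB,\kappa)=0$.

The line bundle $\OO(-\sum a(v)Y_v)$ is trivial on each $Y_v$ by \eqref{eq-aff}. The trivializations differ by a $\kappa^\times$-valued cocycle on the simply connected complex $\BB$, so they can be rescaled to glue on $Y$. Since $H^1(Y,\OO)=0$, the resulting generator lifts to $\widetilde\XX$, and we take this lift for $u$. Uniqueness follows from $H^0(\widetilde\XX,\OO)=R$.
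\end{proof}

We use the complete system of apartments of $\BB$ and its building at infinity \cite[Chapter 11]{AB}. Each apartment has coordinates $z=(z_0,\dots,z_n)\in\RR^r/\RR(1,\dots,1)$ in which the nodes form the image of $\ell\ZZ^r$. The edges at a node $x$ lead to the points $x+\ell e_I$, where $e_I=\sum_{i\in I}e_i$, and $e_I$ corresponds to a flat of rank $|I|$. Write $\bar z$ for the mean of the $z_i$.

Let $\Pi$ be the set of points at infinity given by the directions $e_i$ in all apartments. It is the set of points of a projective space of dimension $n$, whose lines are given by the directions $e_i+e_j$. Fix a node $o$. For $\xi\in\Pi$, let $b_\xi$ be the multiple of its Busemann function such that $b_\xi(o)=0$ and
\[
b_\xi(z)=z_i-\bar z+\text{constant}
\]
on each apartment in which $\xi$ is the direction $e_i$. Every chamber lies in such an apartment. So $b_\xi$ has this form, for some $i$, on each chamber of any apartment. The functions $b_\xi$ are uniformly Lipschitz, and their differences separate the points of $\BB$.

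The ray from a node $x$ to $\xi$ starts along a flat $\xi(x)$ of rank $1$, and every flat of rank $1$ arises in this way. We also write $\xi(x)$ for a linear form generating it. Per unit of lattice length,
\begin{equation}\label{eq-slope}
\text{the slope of $b_\xi$ along $\eps_A$ is }\ [\xi(x)\in A]-\rk A/r,
\end{equation}
where the bracket is $1$ if the condition holds and $0$ otherwise.

Fix $\eta\in\Pi$. By \eqref{eq-slope}, the function $b_\xi-b_\eta$ is given near $x$, up to a constant, by the element $\xi(x)/\eta(x)$ of $M_x$. It is affine on chambers, so by transport along faces it is integral affine on all of $\BB$. Let $u_\xi$ be the corresponding unit.

For a non-zero $g\in\OO(\widetilde X)$ and a vertex $v$, put
\[
\nu_g(v)=\ord_{Y_v}(g)+b_\eta(v),
\]
so that $\nu_{u_\xi}=b_\xi$. Let $\bar g_v\in\OO(U_v)$ be the reduction of $\varpi^{-\ord_{Y_v}(g)}g$. At a node $x$, put $\red_x(g)=\eta(x)\,\bar g_x$, a homogeneous function of degree one. Comparing orders along the boundary shows that $\red_x(u_\xi)$ is a scalar multiple of $\xi(x)$. If $x$ lies in an apartment with directions $\xi_0,\dots,\xi_n$, then the $\xi_i(x)$ form a basis of linear forms. Consequently
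\begin{equation}\label{eq-norm}
\nu_g(x)=\min_i\bigl(\val c_i+b_{\xi_i}(x)\bigr)\qquad\text{for }g=\sum c_iu_{\xi_i},\ c_i\in k .
\end{equation}
In particular the $u_{\xi_i}$ are linearly independent.

\begin{prop}\label{prop-span}
The $k$-vector space $F$ spanned by all the $u_\xi$ has dimension $n+1$.
\end{prop}

\begin{proof}
Put $m=\min_\xi b_\xi$. In an apartment with origin $o$ we have
\[
m(z)=\min_iz_i-\bar z .
\]
Indeed, the derivative of $t\mapsto b_\xi(tz)$ is always one of the numbers $z_i-\bar z$, and the minimum is attained by a direction of the apartment. In particular, on each closed face $m$ agrees with some $b_\xi$.

Let $F^\circ$ be the $R$-module of functions $g$ with $\nu_g\geqslant m$ at all vertices, that is, of sections of $\OO(\sum(b_\eta-m)(v)Y_v)$. It contains every $u_\xi$. We claim that \emph{if $g\in F^\circ-\varpi F^\circ$, then $\nu_g(o)=0$ and $\red_o(g)$ is a linear form.}

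Let $Z$ be the set of vertices where $\nu_g=m$. It is non-empty, and it indexes the components on which the section $g$ is not identically zero. If $v\in Z$ and $v'$ is adjacent to $v$, then
\begin{equation}\label{eq-order}
\ord_{Y_v\cap Y_{v'}}(\bar g_v)\geqslant(m-b_\eta)(v')-(m-b_\eta)(v).
\end{equation}
If equality holds, the section is not identically zero on $Y_v\cap Y_{v'}$, so $v'\in Z$.

Suppose first that $v\in Z$ is interior to a face $C$ of positive dimension. Choose $\xi$ with $m=b_\xi$ on $C$. Write $U_v=U'\times T$ as in (b), and expand $\bar g_v/(\overline{u_\xi})_v$ in characters of $T$ with coefficients in $\OO(U')$. The neighbors of $v$ in $C$ define cocharacters of $T$. By Lemma \ref{lem-toroidal}, the order of our function along such a neighbor is the minimum of the cocharacter on the characters that occur. These orders are non-negative by \eqref{eq-order}, and the cocharacters positively span the cocharacter space. So only the trivial character occurs, and equality holds in \eqref{eq-order}. Thus all neighbors of $v$ in $C$ belong to $Z$. Moving in this way to the boundary of $C$, we see that $Z$ contains a node. We also see that if $Z$ meets the interior of an edge, it contains both ends.

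Now let $y\in Z$ be a node. The slope of $m$ along $\eps_A$ is at least $-\rk A/r$. By \eqref{eq-slope} and \eqref{eq-order}, $\red_y(g)$ has no pole along any hyperplane of the arrangement. It is therefore a non-zero linear form.

If $y\neq o$, choose an apartment with origin $o$ containing $y$, and let $I$ be the set of indices where $y_i$ is minimal. Let $A$ be the flat at $y$ in the direction $e_I$. The slope of $m$ along $\eps_A$ is $1-\rk A/r$. So \eqref{eq-order} says that $\red_y(g)$ vanishes to order at least $1$ along $E_A$. A linear form vanishes there to order at most $1$. Hence equality holds, and $y+\ell e_I\in Z$. This move decreases $\max y_i-\min y_i$ by $\ell$. After finitely many moves we reach $o$, which proves the claim.

Let $\xi_0,\dots,\xi_n$ be the directions of an apartment through $o$, and let $g\in F^\circ$. By the claim, we can subtract from $g$ an $R$-linear combination of the $u_{\xi_i}$ so that the difference vanishes on $Y_o$. By the claim again, the difference lies in $\varpi F^\circ$. Since $R$ is complete and $\bigcap_j\varpi^jF^\circ=0$, iteration shows that $g\in\sum Ru_{\xi_i}$.
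\end{proof}

\begin{lemma}\label{lem-field}
There are a subfield $K_0\subset k$, whose closure $K$ is a local field, and a $K_0$-form $F_0$ of $F$ whose rational lines are exactly the lines $ku_\xi$. The norms $g\mapsto\nu_g(x)$ define a bijection from the nodes of $\BB$ to the vertices of the Bruhat--Tits building of $\PGL(F_K)$, where $F_K=F_0\otimes_{K_0}K$.
\end{lemma}

\begin{proof}
Any two points $\xi_0\neq\xi_1$ of $\Pi$ are among the directions $\xi_0,\dots,\xi_n$ of an apartment. Along a ray with direction $e_0+e_1$, the asymptotic slope of $b_\zeta$ is $1-2/r$ if $\zeta$ lies on the line $\xi_0\xi_1$, and $-2/r$ otherwise. This can be read in an apartment whose boundary contains $\zeta$ and the end of the ray. By \eqref{eq-norm} and Proposition \ref{prop-span}, the first case occurs if and only if $u_\zeta\in ku_{\xi_0}+ku_{\xi_1}$. So $\xi\mapsto ku_\xi$ is an embedding of the kind considered in (e). This gives $K_0$ and $F_0$.

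Let $x$ be a node of an apartment with directions $\xi_i$. Choose $\zeta$ such that all coordinates of $\zeta(x)$ in the basis $\xi_i(x)$ are non-zero. Write a non-zero element of $F_0\cap ku_\zeta$ as $\sum g_i$, with $g_i\in F_0\cap ku_{\xi_i}$. Then the numbers $\nu_{g_i}(x)$ are all equal. By \eqref{eq-norm}, the norm at $x$ is, up to a constant, that of the lattice $\Lambda_x$ with basis $(g_i)$. The map $\red_x$ identifies the lines in the reduction of $\Lambda_x$ with the lines $\xi(x)$. So the residue field of $K_0$ is $\mathbf F_q$.

At the node $x'=x+\ell e_0$ we have $\nu_{g_0}-\nu_{g_1}=\ell$. Applying the previous paragraph to $x'$ gives $\ell\in\val K_0^\times$. Suppose that $c\in K_0$ and $0<\val c<\ell$. Then $g=g_0+cg_1$ is a multiple of some $u_\xi$, with $\xi(x)=\xi_0(x)$. By \eqref{eq-slope} we get $\nu_g(x')=\nu_{g_0}(x')$, which contradicts \eqref{eq-norm}. Hence $K$ is a local field, with a uniformizer $\pi$ of valuation $\ell$.

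Up to homothety, $\Lambda_{x+\ell e_I}$ is spanned by the $\pi^{-1}g_i$ for $i\in I$ and the $g_i$ for $i\notin I$. Every edge at $x$ lies in an apartment, so every neighbor of $[\Lambda_x]$ arises in this way. The map $x\mapsto[\Lambda_x]$ is therefore surjective. It is injective because the differences $b_\xi-b_\eta$ separate points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the sufficiency in (ii). After extending $k$, we are in the situation above. The space $F$ defines a morphism $\varphi:\widetilde X\to\PP(F)^{\rm an}$. For a point $z\in\widetilde X$ and a non-zero $g\in F_0\cap ku_\xi$, the difference
\[
\val g(z)-\nu_g(o)=(b_\xi-b_\eta)(\tau(z))
\]
is bounded independently of $g$. By continuity, no non-zero element of $F_K$ vanishes at $z$. So $\varphi$ takes values in $\Omega^n_K\widehat\otimes_Kk$.

The group $\Gamma$ preserves the labels of the edges, so it acts on $\Pi$. By the uniqueness in Lemma \ref{lem-units}, $\gamma^*u_\xi$ is a constant multiple of $u_{\gamma^{-1}\xi}/u_{\gamma^{-1}\eta}$. Hence $g\mapsto u_{\gamma^{-1}\eta}\,\gamma^*g$ is a linear automorphism of $F$ which permutes the $K_0$-rational lines. This defines a homomorphism $\Gamma\to\PGL(F_K)$ for which $\varphi$ and the bijection of Lemma \ref{lem-field} are equivariant. Now $\Gamma$ acts freely and cocompactly on the building $\BB$. So it is torsion-free, and it maps isomorphically onto a cocompact lattice. By GAGA, $\varphi$ descends to a morphism
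\[
\psi:X\longrightarrow X_\Gamma\otimes_Kk .
\]

Consider the affinoid domain of $\Omega^n_K\widehat\otimes k$ lying over the vertex $[\Lambda_o]$. Its inverse image under $\varphi$ is $\tau^{-1}(o)$, since the $b_\xi-b_\eta$ separate points. Both domains are generic fibers of smooth affine formal schemes, and $\varphi$ comes from a morphism between these. On special fibers this morphism is given by the linear forms $\red_o(g_i)$, so it identifies $U_o$ with the complement of the $\mathbf F_q$-rational hyperplanes. Thus $\varphi$ is an isomorphism over this domain, and $\psi$ is birational.

The relative canonical bundle of $\XX$ is nef on the special fiber by Lemma \ref{lem-toroidal}. So $K_X$ is nef. The ramification divisor of $\psi$ is then effective, exceptional and $\psi$-nef, hence zero by the negativity lemma. Therefore $\psi$ is an isomorphism.

\smallskip
Conversely, let $X$ be a Drinfeld quotient. The standard semistable formal model of $\Omega_K^n$ has the building as its dual complex, and its strata are products of Drinfeld half-spaces over $\mathbf F_q$ \cite{Mus,Ku}. After a finite extension of $k$, there is a $\Gamma$-invariant projective unimodular triangulation of the building whose quotient is a simplicial complex \cite{KKMS}. It defines a semistable model of $X$ whose strata are products of the former ones with tori. This model is linear and thick, and its nodes are the vertices of the building modulo $\Gamma$. At a node, the sum of the $w_A$ over flats of rank $a$ is invariant under $a\mapsto r-a$. Lemma \ref{lem-chern} and \eqref{eq-sum} give $\Phi(X)=0$ and $\bar c_n(X)>0$. This completes (ii), and also proves the necessity in (i).

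\smallskip
Finally, let $n=2$ and let $\XX$ be any linear model. For a line of an arrangement, $w_A+2$ is the number of intersection points on it. For an intersection point, it is the number of lines through it. So Lemma \ref{lem-chern} gives, as in \cite{EFU},
\[
\Phi(U)=\#\{\text{intersection points}\}-\#\{\text{lines}\}.
\]
By (d) and \eqref{eq-sum}, $3c_2-c_1^2=\Phi(X)\geqslant0$. If equality holds, the arrangement at every node is a projective plane. The model is then thick, and (ii) applies.
\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item Suppose that every component of a linear model, with its double locus, is the wonderful compactification of a Drinfeld half-space over a finite field, as studied in \cite{RTW}. Then thickness and the numerical condition are automatic, so $X$ is a Drinfeld quotient. This is a converse to Mustafin's construction in all dimensions $n\geqslant2$. In particular, the dual complex of such a model is never covered by an exotic building, nor by the building of a non-commutative division algebra.
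\item The existence of a local subfield forces $\kappa$ to have positive characteristic.
\item Thickness could be removed from Theorem \ref{main}(ii) if one knew that $\Phi(U)\geqslant0$ for every irreducible arrangement, with equality only for thick ones. For $n=2$ this is (d). We have no proof for $n\geqslant3$.
\end{enumerate}
\end{remark}

\section{Complex ball quotients}

We end with an application to varieties over number fields. Reduction at a finite place refers to the completed maximal unramified extension of the corresponding local field.

\begin{cor}
Let $X$ be a smooth projective surface over a number field $L\subset\mathbf C$ such that $X(\mathbf C)$ is the quotient of the unit ball by a torsion-free lattice $\Delta\subset\mathrm{PU}(2,1)$. If $X$ has linear reduction at one finite place, then it is a Drinfeld quotient at that place and $\Delta$ is arithmetic. The same holds in dimension $n\geqslant3$ for thick linear reduction.
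\end{cor}

\begin{proof}
By Hirzebruch proportionality, Theorem \ref{main} applies. So $X$ becomes isomorphic to some $X_\Gamma$ over an algebraic closure $\bar k$ of $k$, and we identify $\bar k$ with $\mathbf C$ as an abstract extension of $L$. Since $n\geqslant2$, the lattice $\Gamma$ is arithmetic \cite[Chapter IX]{Mar}. It therefore has infinite index in its commensurator, which contains infinitely many double cosets of $\Gamma$.

These double cosets define irreducible finite \'etale self-correspondences of $X$ with distinct images in $X\times X$. Over $\mathbf C$, each of them is the image of the graph of an element of the commensurator of $\Delta$. Hence $\Delta$ has infinite index in its commensurator. By Margulis' criterion \cite[Chapter IX]{Mar}, it is arithmetic.
\end{proof}

\end{document}
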